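\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\D}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\mathbf s}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{hypo}[thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}

\title[Metastability for the nonlinear Boltzmann equation]{Metastability and evaporative cooling for the nonlinear Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the hard sphere Boltzmann equation at low temperature, in a potential well of finite depth with an absorbing boundary. Under non-trapping and rigidity assumptions on the well, data close to a Maxwellian generate global solutions. These follow a Maxwellian of decreasing temperature $h(t)$ and concentrate at the bottom of the well while keeping most of their mass. We prove the Arrhenius law $h(t)\sim S_*/\ln t$, where the activation energy $S_*$ solves a variational problem for the Hamiltonian flow and can exceed the depth of the well. We also establish an Eyring--Kramers formula for the escape rate. When the exit points are joined to the minimum by trajectories, it reduces to the formula of transition state theory.
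\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivations}
This paper deals with a gas of hard spheres held in a potential well of finite depth:
\begin{equation}\label{bolt}
\left\{\begin{aligned}
&\partial_tF+v\cdot\partial_xF-\partial_xV\cdot\partial_vF=Q(F,F),\qquad (x,v)\in\Omega\times\R^3,\\
&F=0\quad\text{for }x\in\partial\Omega,\ v\cdot n(x)<0,\\
&F_{|t=0}=F_0 .
\end{aligned}\right.
\end{equation}
The set $\Omega\subset\R^3$ is a smooth bounded domain with outer normal $n$, and particles reaching its boundary are lost. The collision operator is $Q(F,F)=Q^+(F,F)-F\nu[F]$, with
$$Q^+(f,g)(v)=\frac1{4\pi}\int_{\R^3\times\mathbb S^2}|v-v_*|f(v')g(v_*')\,\D v_*\D\sigma,\qquad \nu[f](v)=\int_{\R^3}|v-v_*|f(v_*)\,\D v_*$$
and $v',v'_*=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$. We write
$$H=\frac{|v|^2}2+V(x),\qquad X=v\cdot\partial_x-\partial_xV\cdot\partial_v .$$
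Suppose that the gas starts near equilibrium, at a temperature $h$ much smaller than the depth $S$ of the well. We want to know how fast it escapes and what remains of it in the long run.

For linear models, the answer is an Eyring--Kramers law: the rate is $\e^{-S/h}$ times a computable prefactor. This was proved for reversible diffusions in \cite{BGK,HKN} and for Fokker--Planck type operators in \cite{HHS,BLM,De}. For linear Boltzmann operators conserving only the mass, Robbe \cite{Ro} located the small eigenvalues and Normand \cite{No1,No2} found their sharp asymptotics. The article \cite{No2}, which is our starting point, proposes as a next step to treat collisions which conserve mass, momentum and energy. At fixed temperature, linear equations with these conservation laws and a confining potential are studied in \cite{CDHMMS,HJL}. For the nonlinear equation with a large potential, the stability of a fixed Maxwellian is known on the torus and in bounded domains \cite{Kim,WW,KL}, with constants which are not uniform in the temperature.

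Our aim is to answer the question for the nonlinear equation itself. It differs from the models of \cite{Ro,No1,No2} in two ways. First, there is no heat bath. Each escaping particle carries away much more than the mean energy, so the gas cools and its temperature becomes an unknown. Second, the collision frequency is proportional to the density, and is thus exponentially small away from the bottom of the well. The escape rate is then governed by the Hamiltonian flow in the whole well, and cannot be computed from a local model at the saddle point.

The phenomenon is known in physics as \emph{evaporative cooling}. Its usual description \cite{LRW} assumes that $F$ is a truncated Maxwellian depending only on $H$; the influence of the collisionless motion is discussed in \cite{SWS}. The closest mathematical work that we know of is due to Carcaud, Chavanis, Lemou and M\'ehats \cite{CCLM}. They obtain logarithmic cooling and concentration for a spatially homogeneous Landau model of Maxwellian type, with absorption at a fixed speed. To our knowledge, no Arrhenius or Eyring--Kramers law has been proved for the nonlinear Boltzmann equation.

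\subsection{Setting and main results}
The potential $V$ is smooth on $\R^3$. Modifying it away from $\overline\Omega$, we may assume that the flow $\Phi_s$ of $X$ is complete.

\begin{hypo}\label{hwell}
The origin belongs to $\Omega$ and is the only critical point of $V$ in $\Omega$. One has $V(0)=0$, the Hessian $\mathcal V_0$ of $V$ at $0$ is positive definite, and $S:=\min_{\partial\Omega}V>0$. At each point $\s$ of $\mathbf j=\partial\Omega\cap\{V=S\}$, the Hessian $\mathcal V_\s^\partial$ of $V|_{\partial\Omega}$ is positive definite. Moreover, either $\partial_nV(\s)>0$, or $\s$ is a non degenerate saddle point of $V$ and $n(\s)$ is an eigenvector for the negative eigenvalue of its Hessian.
\end{hypo}

We call the elements of $\mathbf j$ the \emph{exit points}. The next assumption rules out orbits which stay forever where the gas is too dilute to thermalize them. The logarithm allows for the saddle points.

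\begin{hypo}\label{htrap}
There exist $S_0\in(0,S)$ and $C>0$ such that any arc of trajectory of energy $H\ne S$ lying over $\overline\Omega\cap\{V\ge S_0\}$ has duration at most $C(1+\ln_+|H-S|^{-1})$.
\end{hypo}

Finally, we exclude the undamped rotating and oscillating modes classified in \cite{CDHMMS}.

\begin{hypo}\label{hrig}
One of the following holds.
\begin{itemize}
\item[a)] The eleven functions $x_i$, $\partial_iV$, $(x\wedge\partial_xV)_i$ $(1\le i\le3)$, $|x|^2$ and $2V+x\cdot\partial_xV$ are linearly independent on every neighborhood of $0$.
\item[b)] The eigenvalues of $\mathcal V_0$ are simple, $V$ is even and $\Omega=-\Omega$. In that case we only consider data such that $F_0(-x,-v)=F_0(x,v)$.
\end{itemize}
\end{hypo}

Condition a) holds for an open dense set of $4$-jets of $V$ at $0$ (Appendix \ref{appkorn}). A geometric criterion for Hypothesis \ref{htrap} and examples are given in Appendix \ref{appex}. These three hypotheses are in force in all the results of this section.

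For $N,h>0$, let
$$M_{N,h}=N\,\e^{-H/h}\Big/\int_{\Omega\times\R^3}\e^{-H/h}\,\D x\D v .$$
We fix an arbitrary $a\in(0,1/2)$ and consider Borel data satisfying
\begin{equation}\label{data}
|F_0-M_{N_0,h_0}|\le M_{N_0,h_0}\min\big(1,\e^{a(H-S)/h_0}\big),\qquad ah_0\le N_0\le 1/a .
\end{equation}
This includes $M_{N_0,h_0}$ and its truncation to $\{H<S\}$. The collision frequency at the bottom of the well is of order $N_0/h_0$. It may thus be of order one, as in \cite{No2}, or large. Solutions are understood along characteristics, as specified in Section \ref{seclocal}. We denote by $M_t=M_{N(t),h(t)}$ the Maxwellian with the same total mass and energy as $F(t)$.

\begin{thm}\label{thmglobal}
There exists $h_*>0$ such that, if \eqref{data} holds with $h_0\le h_*$, then \eqref{bolt} has a unique global solution. The functions $N$ and $h$ are non increasing, and $N(t)\ge(1-4h_0/S)N_0$. For all $t\ge0$, with $h=h(t)$,
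$$\|F(t)-M_t\|_{L^1}\le C\e^{-\frac{S}{h|\ln h|}}\qquad\text{and}\qquad \Big|\frac{F(t)}{M_t}-1\Big|\le4\,\e^{-\frac{S-H}{h|\ln h|}}\quad\text{on }\{H\le S-h\}.$$
\end{thm}

It remains to describe $N(t)$ and $h(t)$. For $z=(x,v)$, we write $z_s=(x_s,v_s)=\Phi_{-s}(z)$ for the \emph{backward} trajectory, and $t_-(z)=\inf\{s>0\,;\,x_s\notin\Omega\}$. The outgoing boundary $\Gamma_+=\{x\in\partial\Omega,\ v\cdot n>0\}$ carries the flux measure $\D\varsigma=v\cdot n\,\D x\D v$. Let
$$\mathcal E=\{z_s\,;\,z\in\Gamma_+,\ 0<s<t_-(z)\}$$
be the open set of the states which escape without further collision. We define the \emph{activation energy}
\begin{equation}\label{Sstar}
S_*=\inf\Big\{\frac{|v|^2}2+2V(x)\,;\,(x,v)\in\mathcal E\Big\}.
\end{equation}
The potential is counted twice because two particles have to meet at $x$ in order to create the state $(x,v)$.

\begin{thm}[Arrhenius law]\label{thmarr}
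One has $S\le S_*\le2S$. If $h_*$ is small enough, the solutions of Theorem \ref{thmglobal} satisfy $h(t)\to0$ as $t\to\infty$, and
$$h(t)=\frac{S_*+o(1)}{\ln\big(t+\e^{S_*/h_0}\big)}\qquad\text{for all }t\ge0,$$
where $o(1)$ tends to $0$ with $h(t)$, uniformly in $t$ and in the data. In particular, $F(t)$ converges weakly to $N_\infty\delta_{(0,0)}$ with $N_\infty\ge(1-4h_0/S)N_0$.
\end{thm}

Thus the temperature stays equivalent to $h_0$ up to times of order $\e^{S_*/h_0}$, and then decays logarithmically. Most of the gas never leaves the well. The inequality $S_*>S$ does occur (Example \ref{exharm}), so even the exponent of the classical law can fail.

We now turn to the prefactor. For $M=M_{N,h}$, we introduce the optical depth of a trajectory, the transmission coefficient and Eyring's constant:
$$\tau(z)=\int_0^{t_-(z)}\nu[M](z_s)\,\D s,\qquad \kappa(N,h)=\frac{\int_{\Gamma_+}(1-\e^{-\tau})M\,\D\varsigma}{\int_{\Gamma_+}M\,\D\varsigma},\qquad \varrho=\frac1{2\pi}\sum_{\s\in\mathbf j}\Big(\frac{\det\mathcal V_0}{\det\mathcal V^\partial_\s}\Big)^{1/2}.$$

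\begin{thm}[Eyring--Kramers formula]\label{thmek}
For almost every $t>0$, the solutions of Theorem \ref{thmglobal} satisfy
$$\frac{\dot N}{N}=-\varrho\,\big(\kappa(N,h)+r_1\big)\,\e^{-S/h},\qquad \dot h=-\frac{S\varrho}{3}\big(\kappa(N,h)+r_2\big)\,\e^{-S/h},$$
with $|r_1|+|r_2|\le C\big(h|\ln h|+h^{-2}t^{-1}\big)$.
\end{thm}

Each exit point $\s$ has a descending trajectory. If $\partial_nV(\s)>0$, it is the one released at rest from $\s$. If $\s$ is a saddle point, it is the branch of the unstable curve of $(\s,0)$ which enters $\Omega$. We say that $\s$ is \emph{joined to the minimum} if this trajectory reaches $x=0$ before returning to $\partial\Omega$. This holds for instance if $V$ and $\Omega$ are invariant under the half-turn about the line $\R\s$.

\begin{cor}\label{coreyring}
Assume that all the exit points are joined to the minimum. Then $S_*=S$, and $\kappa(N,h)\to1$ when $h\to0$ and $N/h\to\infty$. As $t\to\infty$, every solution of Theorem \ref{thmglobal} satisfies
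$$\frac S{h(t)}=\ln t+2\ln\ln t+\ln\frac\varrho3+o(1),\qquad -\dot N(t)\sim N_\infty\,\varrho\,\e^{-S/h(t)}\sim\frac{3N_\infty}{t(\ln t)^2}.$$
\end{cor}

In this situation, the rate $\varrho\,\e^{-S/h}$ of transition state theory \cite{Ey,HTB} is therefore asymptotically exact. On the other hand, when $\kappa$ is smaller than the remainders, Theorem \ref{thmek} only gives an upper bound, and we determine the exponent but not the prefactor. Rotationally symmetric wells and potentials with several wells are not covered by our hypotheses.

The proofs use no spectral theory. In Section \ref{secprelim}, we construct a weight which is exponentially smaller than the Maxwellian at the bottom of the well and comparable to it at the energy $S$. For this weight, collisions act as a contraction on fast particles. In Section \ref{secwindow}, we handle slow particles by an entropy argument, on a time window which is long enough for the gas to relax but too short for it to cool. Sliding this window gives the global solution in Section \ref{secglobal}, and the rates are computed in Section \ref{secmain}. We borrow from \cite{Gu1,Gu2,Kim} the passage from integral to pointwise bounds by an iterated Duhamel formula. The use of $\sqrt{F/M}-1$ comes from the theory of hydrodynamic limits \cite{SR}, and that of Korn type inequalities from \cite{DV,CDHMMS}. The induction on the velocity in Section \ref{secarr} is modeled on the spreading argument of \cite{Ca,PW}.

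\section{Preliminaries}\label{secprelim}

In the proofs we write $\beta=1/h$, which is always assumed to be large. Unless otherwise stated, the positive constants $C$ and $c$ depend only on $V$, $\Omega$ and $a$.

\subsection{Local solutions and balance laws}\label{seclocal}
The bilinear operator $Q^+$ is symmetric and positive. We use Carleman's representation \cite{Ca}
\begin{equation}\label{carl}
Q^+(f,g)(v)=\frac1\pi\int_{\R^3}\frac{f(v')}{|v-v'|}\Big(\int_{v+(v-v')^\perp}g\Big)\D v'.
\end{equation}
For functions of $E=|v|^2/2$ only, we also have the classical formula (see \cite{Ca,LRW})
\begin{equation}\label{iso}
Q^+(f,g)(E)=8\pi\iint_{E',E_*',E_*\ge0}\Big(\frac{\min(E,E_*,E',E'_*)}{E}\Big)^{1/2}f(E')g(E'_*)\,\D E'\D E'_*,
\end{equation}
where $E_*=E'+E'_*-E$. In particular $Q^+(f,g)\le8\pi\|f\|_{L^1(\D E)}\|g\|_{L^1(\D E)}$. Set
$$w=(1+H)^{-2}\e^{-H},\qquad \hat w=\big(1+|H-S|^{-1/2}\big)w,\qquad \tilde w=(1+H)^{1/2}w .$$
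Then $\int_y^\infty\hat w\,\D H\le Cw(y)$ and $\int_y^\infty\tilde w\,\D H\le\tilde w(y)$ for $y\ge0$. When $f=g$ in \eqref{iso}, we may assume by symmetry that $E'\le E_*'$, so that $E'_*\ge\max(E/2,E-E')$. Integrating first in $E'_*$ gives
\begin{equation}\label{ww}
Q^+(\hat w,\hat w)\le Cw,\qquad Q^+(\tilde w,\tilde w)\le C\tilde w .
\end{equation}

By a \emph{solution}, we mean a Borel function $F\ge0$ such that $F/w$ is bounded locally in time and which satisfies the integral form of \eqref{bolt} along every characteristic, with the value $0$ at the point where the characteristic enters $\Omega$. The same formula defines $F$ on $\Gamma_+$. We denote the outgoing fluxes and the entropy dissipation by
$$J=\int_{\Gamma_+}F\,\D\varsigma,\qquad J_H=\int_{\Gamma_+}HF\,\D\varsigma,\qquad D(t,x)=\frac1{4\pi}\int|v-v_*|\big(\sqrt{F'F'_*}-\sqrt{FF_*}\big)^2\D v\D v_*\D\sigma .$$
Given a fixed Maxwellian $M=M_{N,h}$, the relative entropy is $\mathcal H=\int(F\ln(F/M)-F+M)\,\D x\D v$.

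\begin{lem}\label{local}
If $0\le F_0\le Aw$, there is a unique solution on $[0,c/A]$. Every solution satisfies $\frac{\D}{\D t}\int F=-J$ and $\frac\D{\D t}\int HF=-J_H$. Moreover, for $t\le t'$ and $L\ge0$,
\begin{equation}\label{Hthm}
\mathcal H(t')+\int_t^{t'}\!\!\int_\Omega D\le\mathcal H(t)+L\big(N(t)-N(t')\big)+\e^{-L}(t'-t)\int_{\Gamma_+}M\,\D\varsigma .
\end{equation}
\end{lem}

\begin{proof}
Send $F$ to the solution $\tilde F$ of $(\partial_t+X+\nu[F])\tilde F=Q^+(F,F)$ with the given initial and boundary values. By \eqref{ww}, this map preserves $\{0\le F\le2Aw\}$ on $[0,c/A]$. Since $w\,\nu[\tilde w]\le C\tilde w$, it is a contraction for the norm $\sup|F|/\tilde w$. The same estimate gives uniqueness. In particular, evenness is propagated in case b) of Hypothesis \ref{hrig}.

The balance laws follow from Green's formula for $\partial_t+X$ \cite{Ba}. Apply this formula also to $(F+\eta w)\ln(F+\eta w)$ and let $\eta\downarrow0$. The term containing $Q^+$ converges monotonically, and all the others have finite limits. Hence $Q^+(F,F)\ln F$ is integrable and the usual symmetrization is legitimate. As $(y-y')\ln(y/y')\ge4(\sqrt y-\sqrt{y'})^2$, we get
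$$\frac{\D\mathcal H}{\D t}+\int_\Omega D\le\int_{\Gamma_+}M(u-u\ln u)\,\D\varsigma,\qquad u=F/M .$$
By concavity $u-u\ln u\le Lu+\e^{-L}$, which yields \eqref{Hthm}.
\end{proof}

The mean energy $U(\beta)=\int HM_{1,1/\beta}$ is a decreasing bijection of $(0,\infty)$. Laplace's method gives $U=3\beta^{-1}+O(\beta^{-2})$ and $-U'=3\beta^{-2}+O(\beta^{-3})$. With $\beta(t)=1/h(t)$, the balance laws read
\begin{equation}\label{ode}
\dot N=-J,\qquad -NU'(\beta)\dot\beta=J_H-U(\beta)J .
\end{equation}
Since $H\ge S$ on $\Gamma_+$, we have $J_H\ge SJ$. Thus $\beta(t)$ is non decreasing and $S(N(0)-N(t))\le N(0)U(\beta(0))$. Besides, \eqref{data} implies
\begin{equation}\label{init}
|N(0)/N_0-1|+|\beta(0)-1/h_0|\le h_0^{-C}\e^{-aS/h_0}.
\end{equation}
It follows that $N(t)\ge(1-4h_0/S)N_0$ as long as the solution exists.

\subsection{Choice of the weight}
Let $\delta=(S-S_0)/4$. A trajectory of large energy stays in $\Omega$ for a time $O(H^{-1/2})$. Together with Hypothesis \ref{htrap}, this gives the following two facts, in which $\ell(H)=C(1+\ln_+|H-S|^{-1})$.
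\begin{itemize}
\item[(T1)] Along an arc of duration $s$ in $\Omega$, the integral of $\la v\ra=(1+|v|^2)^{1/2}$ is at most $C(1+s)$.
\item[(T2)] An arc of duration $\ell(H)$ in $\Omega$ spends a time at least $c$ in $\{V\le S-3\delta\}$.
\end{itemize}
We call a triple $(N,\beta,\theta)$ \emph{admissible} if
$$\frac a{8\beta}\le N\le\frac2a,\qquad \frac1{\ln\beta}\le\theta\le\theta_0:=\min\Big(\frac a2,\frac\delta{4S}\Big).$$
To such a triple we associate $M=M_{N,1/\beta}$, the numbers
$$\eps=\e^{-\theta\beta S},\qquad \Lambda=\e^{\beta(S-2\delta)},$$
and the weight
\begin{equation}\label{weight}
m=m_1+m_2,\qquad m_1=\e^{\theta\beta(H-S)}M,\qquad m_2=\e^{-K\beta}\hat w .
\end{equation}
The constant $K\ge4\max_{\overline\Omega}V$ is fixed in Lemma \ref{action}. The main term is $m_1$. The term $m_2$ accounts for the particles which lag behind the cooling, either because they are very fast or because they linger near a saddle point. Note that $m$ is a function of $H$, that $\eps=O(\beta^{-\infty})$, and that $\Lambda^{-1}\le\e^{-2\beta\delta}\le\eps^8$. Moreover
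\begin{equation}\label{mfacts}
\eps M\le m_1,\qquad M\le m_1\ \text{ on }\{H\ge S\},\qquad m_2\le m_1\ \text{ on }\{H\le S-1/\beta\},
\end{equation}
\begin{equation}\label{mflux}
\int_{\Gamma_+}(1+H)\,m\,\D\varsigma\le\beta^C\e^{-\beta S}.
\end{equation}

\begin{lem}\label{compare}
Let $(N,\beta,\theta)$ be admissible, and let $\bar M,\bar m$ correspond to a triple with $|\bar N/N-1|+|\bar\beta-\beta|+|\bar\theta-\theta|\le\beta^C\eps^2$. Then $|\bar M-M|+|\bar m-m|\le\eps^{1/2}m$.
\end{lem}

\begin{proof}
We have $\bar m_2/m_2=1+O(\beta^C\eps^2)$. On $\{H\le\beta\}$, the same holds for $\bar M/M$ and $\bar m_1/m_1$, and we use $\eps M\le m$. On $\{H\ge\beta\}$, the functions $M,\bar M,m_1,\bar m_1$ are bounded by $\e^{-\beta H/2}\le\eps m_2$.
\end{proof}

\begin{lem}\label{hell}
Let $F\ge0$ satisfy $|F-M|\le4m$, and set $G=\sqrt{F/M}-1$. Then
\begin{equation}\label{G2}
MG^2\le C\big(\eps^2\e^{2\theta\beta H}M+m_2\big),
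\end{equation}
\begin{equation}\label{HG}
c\|F-M\|_{L^1}^2\le\mathcal H\le C\int MG^2+\eps^2\e^{-c\beta}\le1 .
\end{equation}
\end{lem}

\begin{proof}
We have $MG^2\le\min(|F-M|^2/M,|F-M|)$. Distinguishing the cases $m_2\le m_1$ and $m_2>m_1$ gives \eqref{G2}. For $u=F/M$, one has $G^2\le u\ln u-u+1\le CG^2(1+\ln_+u)$. The first inequality of \eqref{HG} follows by Cauchy--Schwarz. On $\{H\le S/2\}$ we have $u\le9$. On the complement we use \eqref{G2} and $\ln_+u\le C\beta(1+H)+\ln_+|H-S|^{-1}$. This gives the second inequality, and the third one follows from \eqref{G2}.
\end{proof}

\subsection{Action of the collision operator}
Write $M=\rho(x)\mu(v)$ with $\int\mu=1$, and set $\nu=\nu[M]$, $\xi=\sqrt\beta\,v$ and $\lambda(y)=N\beta\,\e^{-\beta y}$. Then
\begin{equation}\label{nu}
\nu\asymp\rho\beta^{-1/2}\la\xi\ra\asymp\lambda(V)\la\xi\ra=\lambda(H)\la\xi\ra\,\e^{|\xi|^2/2}.
\end{equation}
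If $F$ is a solution, then $f=F-M$ satisfies
\begin{equation}\label{eqf}
(\partial_t+X+\nu)f=\mathcal R:=2Q^+(M,f)-M\nu[f]+Q^+(f,f)-f\nu[f].
\end{equation}
We set
$$q=f/m,\qquad I(t,x)=\int|q(t,x,v)|\,\mu(v)\,\D v .$$
By \eqref{iso}, the shell $\{H=S\}$, on which $m$ is infinite, does not contribute to the collision integrals.

\begin{lem}\label{action}
One can choose $K$ so that the following holds for admissible triples with $\beta$ large. If $|q(t,x,\cdot)|\le4$, then at $(t,x)$
\begin{equation}\label{Rbound}
\frac{|\mathcal R|}m\le\nu\Big(A\,\1_{V\le S-\delta}+C\e^{-\theta\beta\delta}+\frac1{10}\1_{H\ge K/2}\Big)+\beta^C\e^{-\beta(S-\delta)}\la v\ra,
\end{equation}
where the function $A$ satisfies
\begin{equation}\label{Abound}
A\le\frac C{\theta\la\xi\ra^2},\qquad\text{and}\qquad A\le C_R\,I^{1/2}\quad\text{for }|\xi|\le R .
\end{equation}
\end{lem}

\begin{proof}
In this proof, the constants do not depend on $K$. Let $\mathcal R_1=2Q^+(M,qm_1)-M\nu[qm_1]$ and $A=|\mathcal R_1|/(\nu m)$. At fixed $x$,
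$$M(E')\,m_1(E'_*)=\rho\,(\beta/2\pi)^{3/2}\,m_1(E)\,\e^{-\theta\beta E'-(1-\theta)\beta E_*}.$$
Bounding the minimum in \eqref{iso} by $\min(E,E_*)$, we get $Q^+(M,m_1)\le C\rho\beta^{-1/2}\theta^{-1}\la\xi\ra^{-1}m_1$. We also have
\begin{equation}\label{num1}
\nu[m_1]\le C\e^{\theta\beta(V-S)}\nu,
\end{equation}
so that $M\nu[m_1]\le C\e^{-\theta|\xi|^2/2}\nu m_1$. This proves the first bound on $A$. For $|\xi|\le R$, we use \eqref{carl} and the fact that the integral of $M$ over a plane is at most $\rho\beta^{1/2}$. This yields
$$A\le C_R\int|q(\xi')|\big(|\xi-\xi'|^{-1}+|\xi-\xi'|\big)\e^{-(1-\theta)|\xi'|^2/2}\,\D\xi',$$
and the second bound follows by Cauchy--Schwarz.

Since $m_1$ is a Maxwellian, $Q^+(m_1,m_1)=m_1\nu[m_1]$. Therefore
$$|\mathcal R-\mathcal R_1|\le C\big(m\,\nu[m_1]+(M+m)\nu[m_2]+Q^+(M+m,m_2)\big).$$
The first term is estimated by \eqref{num1}. The second one is at most $\e^{-\beta S}\la v\ra m$, because $\nu[m_2]\le C\e^{-K\beta}\la v\ra$ and $\eps M\le m$. For $H\le K/2$, \eqref{iso} shows that the third one is at most $\beta^C\e^{-K\beta}\le\e^{-\beta S}m_1$.

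Let now $H\ge K/2$, so that $E\ge K/4$. By \eqref{ww}, $Q^+(m_2,m_2)\le\e^{-\beta S}m_2$. For $g=M$ or $g=m_1$, bound the minimum in \eqref{iso} by $E'$ and integrate over $E'_*\ge(E-E')_+$. As $|w'|\le3w$, we obtain
$$Q^+(g,m_2)\le\frac{C}{\sqrt E}\,\e^{-K\beta}w(H)\int_0^\infty\sqrt{E'}\,g(E')\,\e^{3E'}\D E'\le\frac C{\sqrt E}\,m_2\int g\,\D v\le\frac CE\,\nu[g]\,m_2 .$$
Altogether,
$$|\mathcal R-\mathcal R_1|\le Cm\Big(\big(\e^{\theta\beta(V-S)}+K^{-1}\1_{H\ge K/2}\big)\nu+\e^{-\beta S}\la v\ra\Big).$$
We fix $K\ge10C$. To conclude, observe that $(\theta^{-1}+\e^{\theta\beta(V-S)})\nu\le\beta^C\e^{-\beta(S-\delta)}\la v\ra$ when $V\ge S-\delta$.
\end{proof}

By (T1), the integral of the last term of \eqref{Rbound} along an arc of duration at most $3\Lambda$ is bounded by $\beta^C\e^{-\beta\delta}$.

\section{Relaxation on an intermediate time scale}\label{secwindow}

In this section, we fix $\theta_1\in(0,\theta_0]$ and consider admissible triples with $\theta\ge\theta_1$. Constants may depend on $\theta_1$, and $o(1)$ refers to the limit $\beta\to\infty$, uniformly in all the other data. The Maxwellian $M$ does not depend on time.

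\begin{prop}\label{window}
There exists $\beta_*(\theta_1)$ such that the following holds for $\beta\ge\beta_*(\theta_1)$. Let $F$ be a solution on $[t_0,t_1]$ with $t_1-t_0\le3\Lambda$, which is even in case b) of Hypothesis \ref{hrig}. Assume that $|q|\le4$ on this interval, and that $F(t_1)$ has the same mass and energy as $M$. Assume also one of the following:
\begin{itemize}
\item[(A)] $t_1-t_0=3\Lambda$;
\item[(B)] $|q(t_0)|\le5/4$ everywhere, and $|q(t_0)|\le\eps^{1/3}$ on $\{H\le S/2\}$.
\end{itemize}
Then $|q(t_1)|\le2$ on $\{|H-S|\ge\e^{-\beta^2}\}$.
\end{prop}

We work under these assumptions until the end of the section.

\subsection{Decay of the entropy}
The bound $|q|\le4$ only gives $\mathcal H\le C\eps^2$. We first gain an exponential factor.

\begin{lem}\label{entropy}
One has $\mathcal H(t)\le\eps^2\e^{-c\beta}$ for $t\in[t_0+\Lambda,t_1]$ in case (A), and for $t\in[t_0,t_1]$ in case (B).
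\end{lem}

\begin{proof}
By \eqref{mflux} and \eqref{Hthm} with $L=0$, the entropy increases by at most $\beta^C\e^{-2\beta\delta}\le\eps^4$ on any subinterval of $[t_0,t_1]$. In view of \eqref{HG}, it suffices to prove that
\begin{equation}\label{goalG}
\int MG^2\,\D x\D v\le\eps^2\e^{-c\beta}
\end{equation}
at some time of $[t_0,t_0+\Lambda]$ in case (A), and at time $t_0$ in case (B). In case (B), we use $MG^2\le4\eps^{2/3}m_1^2/M$ on $\{H\le S/2\}$ and \eqref{G2} elsewhere.

Consider case (A). By \eqref{Hthm}, the total dissipation on $[t_0,t_1]$ is at most $2$. Hence there is an interval $\mathsf T\subset[t_0,t_0+\Lambda]$ of length one with
\begin{equation}\label{smallD}
\int_{\mathsf T}\int_\Omega D\le4/\Lambda\le\eps^4 .
\end{equation}
Let $P$ be the orthogonal projection of $L^2(\mu\,\D v)$ onto the span of $1$, $v$ and $|v|^2$. After scaling, the spectral gap of the linearized hard sphere operator (see \cite{BM}) reads
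$$\int|v-v_*|\,\mu\mu_*\,(G'+G'_*-G-G_*)^2\,\D v\D v_*\D\sigma\ge c\beta^{-1/2}\|(1-P)G\|_{L^2(\mu)}^2 .$$
On the other hand,
$$\sqrt{F'F'_*}-\sqrt{FF_*}=\sqrt{MM_*}\,\big(G'+G_*'-G-G_*+G'G'_*-GG_*\big),$$
and \eqref{G2} gives $\int\la v\ra^4MG^2\,\D v\le\beta^C\eps^2$ for all $(t,x)$. It follows that
\begin{equation}\label{micro}
\rho^2\|(1-P)G\|^2_{L^2(\mu)}\le\beta^C(D+\eps^4).
\end{equation}
Write $f=2MG+MG^2=Mp+r$, with $p=2PG$ and $r=2M(1-P)G+MG^2$. By \eqref{micro} and Cauchy--Schwarz,
\begin{equation}\label{rQ}
\int\la v\ra^4|r|\,\D v+\int\la v\ra^3|Q(F,F)|\,\D v\le\beta^C\big(\sqrt D+\eps^2\big).
\end{equation}
For the second integral, we have factored $F'F'_*-FF_*$ as a difference of squares.

Fix a ball $B\subset\Omega$ centered at $0$ on which $V\le\theta_1S/2$, and let $\mathcal O=\mathsf T\times B$. On $B$, the function $1/\rho$ and its gradient are bounded by $\beta^C\eps^{-1/2}$. In the sense of distributions,
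$$M(\partial_t+X)p=Q(F,F)-(\partial_t+X)r,$$
and $(\partial_t+X)p$ is a polynomial of degree at most $3$ in $v$. We test this identity against $\varphi(t,x)\rho(x)^{-1}\pi(v)$, where $\varphi\in\mathcal C_c^\infty(\mathcal O)$ and $\pi$ runs through the basis of the polynomials of degree at most $3$ which is dual to the monomials in $L^2(\mu)$. The coefficients of $\pi$ are $O(\beta^C)$. By \eqref{smallD} and \eqref{rQ}, the coefficients of $(\partial_t+X)p$ are therefore bounded by $\beta^C\eps^{3/2}$ in $H^{-1}(\mathcal O)$.

We now apply Lemma \ref{korn}, in which $\beta$ does not appear. It provides $\bar p=\alpha_0+\alpha_1H$, with constant $\alpha_0$ and $\alpha_1$, such that the coefficients of $p-\bar p$ are bounded by $\beta^C\eps^{3/2}$ in $L^2(\mathcal O)$. With \eqref{micro}, this gives
$$\int_{\mathcal O\times\R^3}M(2G-\bar p)^2\le\beta^C\eps^3 .$$
Since $\int MG^2\le C\eps^2$ and $\int\bar p^2\mu\,\D v\ge c\beta^{-2}(\alpha_0^2+\alpha_1^2)$, we deduce that $|\alpha_0|+|\alpha_1|\le\beta^C\eps$. Outside $B$ we have $V\ge c$. By \eqref{G2}, the integrals of $MG^2$ and $M\bar p^2$ over $(\Omega\setminus B)\times\R^3$ are thus at most $\eps^2\e^{-c\beta}$. Hence
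\begin{equation}\label{Gp}
\int_{\mathsf T\times\Omega\times\R^3}M(2G-\bar p)^2\le\eps^2\e^{-c\beta}.
\end{equation}

Finally, the mass and energy of $f$ vanish at $t_1$, so by \eqref{mflux} they are bounded by $\eps^4$ on $[t_0,t_1]$. As $2MG=f-MG^2$, we get $|\int MG\bar p\,\D x\D v|\le\beta^C\eps^3$. Combining this with \eqref{Gp} and $4G^2\le(2G-\bar p)^2+4G\bar p$, we find that \eqref{goalG} holds on average over $\mathsf T$.
\end{proof}

\subsection{Pointwise estimates}
Let $\eta>0$. Choose $R=R_\eta$ so that $A\le\eta/2$ for $|\xi|\ge R$, and define the \emph{slow region}
$$\mathcal S=\{|\xi|\le R,\ V\le S-\delta\}.$$
By \eqref{nu}, $\nu\ge c\lambda(H)$ everywhere and $\nu\le C_\eta\lambda(H)$ on $\mathcal S$. Let $\tau_s=\int_0^s\nu(z_{s'})\,\D s'$, so that $\int\nu(z_s)\e^{-\tau_s}\D s\le1$. Since $m$ is constant along trajectories, Duhamel's formula for \eqref{eqf} and Lemma \ref{action} give, for $\beta$ large and $s_1\le\min(t-t_0,t_-(z))$,
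\begin{equation}\label{duh}
\begin{aligned}
|q(t,z)|\le{}&\e^{-\tau_{s_1}}|q(t-s_1,z_{s_1})|+\eta+\tfrac1{10}\1_{H\ge K/2}\\
&+C_\eta\int_0^{s_1}\lambda(H)\,\e^{-c\lambda(H)s}\,I(t-s,x_s)^{1/2}\,\1_{\mathcal S}(z_s)\,\D s .
\end{aligned}
\end{equation}
We first show that $I$ is small in the dense part of the gas.

\begin{lem}\label{average}
For every fixed $\lambda_0>0$, one has $I(t,x)=o(1)$ uniformly for $\max(t_0,t_1-\Lambda)\le t\le t_1$ and $\lambda(V(x))\ge\lambda_0$.
\end{lem}

\begin{proof}
Let $\mathcal D=\{x\in\Omega\,;\,\beta V(x)\le2\ln\beta\}$. On this set $m\ge\eps\rho\mu\ge\beta^{-C}\eps\mu$. At all the times covered by Lemma \ref{entropy}, \eqref{HG} then yields
\begin{equation}\label{intI}
\int_{\mathcal D}I\,\D x\le\beta^C\eps^{-1}\|f\|_{L^1}\le\e^{-c\beta}.
\end{equation}

Let $(t,x)$ be as in the statement and $\lambda=\lambda(V(x))\in[\lambda_0,C\beta]$. Given $\eta>0$, choose $R'$ such that the velocities with $|\xi|>R'$ contribute at most $\eta$ to $I$. For $|\xi|\le R'$, we have $c_\eta\lambda\le\lambda(H)\le\lambda$, and the trajectory stays in $\mathcal D$. We apply \eqref{duh} with $s_1=\min(s_*,t-t_0)$, where $s_*$ is a large constant depending on $\eta$ and $\lambda_0$. The first term is at most $\eta$: this follows from the damping if $s_1=s_*$, and from (B) otherwise. Therefore
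\begin{equation}\label{Iint}
I(t,x)\le3\eta+C_\eta\int_0^{s_1}\lambda\,\e^{-c_\eta\lambda s}\Big[\int_{|\xi|\le R'}I(t-s,x_s)^{1/2}\mu\,\D v\Big]\D s .
\end{equation}
The bracket is at most $2$. Let $\omega_i^2$ be the eigenvalues of $\mathcal V_0$. For $\zeta>0$, call a time $s\le s_*$ \emph{bad} if $s\le\zeta/\lambda$ or if $|\sin\omega_is|\le\zeta s$ for some $i$. For small $\zeta$, the times of the second kind lie in $[c,s_*]$, where $\lambda\e^{-c_\eta\lambda s}\le C_\eta$, and their measure tends to $0$ with $\zeta$. We can thus fix $\zeta$, independently of $\lambda$ and $\beta$, so that the bad times contribute at most $\eta$ to \eqref{Iint}.

On $\mathcal D$, the Hessian of $V$ is $\mathcal V_0+o(1)$. By Gronwall's lemma,
$$\partial_vx_s=-\mathcal V_0^{-1/2}\sin\big(s\mathcal V_0^{1/2}\big)+s\cdot o(1)\qquad\text{for }s\le s_*,\ |\xi|\le R'.$$
If $s$ is not bad, the map $v\mapsto x_s$ is thus injective on the ball $\{|\xi|\le R'\}$, and its Jacobian is at least $c(\zeta s)^3\ge\beta^{-C}$. By Cauchy--Schwarz and \eqref{intI}, the bracket in \eqref{Iint} is then at most $\beta^C\e^{-c\beta}$. Hence $I(t,x)\le4\eta+o(1)$, and $\eta$ is arbitrary.
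\end{proof}

\begin{proof}[Proof of Proposition \ref{window}]
We apply \eqref{duh} with $\eta=1/10$, $t=t_1$ and $s_1=\min(\Lambda,t_1-t_0,t_-(z))$. Let us check that the first term is at most $5/4$. If $s_1=t_-(z)$, then $H\ge S$ and $F$ vanishes at the entry point, where consequently $|q|=M/m\le1$. If $s_1=t_1-t_0$, we are in case (B). If $s_1=\Lambda$, then (T2) and $\ell(H)\le C\beta^2$ give
$$\tau_\Lambda\ge c\beta^{-2}\Lambda\,\lambda(S-3\delta)\ge\beta^{-C}\e^{\beta\delta}.$$
It remains to bound the last term of \eqref{duh} by $1/2$. Let $\lambda_0\in(0,1)$ be a constant to be chosen. If $\lambda(H)\ge\lambda_0$, then $\lambda(V(x_s))\ge\lambda_0$ for all $s$, and this term is $o(1)$ by Lemma \ref{average}.

Suppose now that $\lambda(H)<\lambda_0$. We show that the force drives the particle quickly out of $\mathcal S$. If $z_{s_0}\in\mathcal S$, then
$$\beta V(x_{s_0})\ge\ln\frac a{8\lambda_0}-\frac{R^2}2=:L^2,$$
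and $L$ is large when $\lambda_0$ is small. By Hypothesis \ref{hwell}, $|\partial_xV|^2\ge cV$ on $\Omega\cap\{V\le S-\delta\}$. Thus $g:=|\partial_xV(x_{s_0})|\ge cL\beta^{-1/2}\ge|v_{s_0}|$. Since the Hessian of $V$ is bounded, there is a constant $c_0>0$ such that $|\partial_xV(x_s)-\partial_xV(x_{s_0})|\le g/2$ for $|s-s_0|\le c_0$. For these times
$$|v_s|\ge\tfrac12g|s-s_0|-R\beta^{-1/2},$$
so $z_s\in\mathcal S$ implies $|s-s_0|\le CR/L$. Consequently, the trajectory spends a time at most $CR/L$ in $\mathcal S$ during any interval of length one. The last term of \eqref{duh} is then bounded by
$$\frac{C}{L}\,\lambda(H)\sum_{k\ge0}\e^{-c\lambda(H)k}\le\frac CL,$$
which is at most $1/2$ if $\lambda_0$ is small enough.
\end{proof}

\section{Construction of the global solution}\label{secglobal}

We let $\theta$ tend slowly to $0$ with the temperature. Choose numbers $b_k$, $k\ge1$, such that $b_{k+1}\ge b_k+1$, $b_k\ge\beta_*(\theta_0/(k+1))$ and $\ln b_k\ge(k+1)/\theta_0$. Let $\vartheta$ be the piecewise affine function on $[b_1,\infty)$ with $\vartheta(b_k)=\theta_0/k$. It is $1$-Lipschitz, it tends to $0$, it satisfies $\vartheta(\beta)\ge1/\ln\beta$, and Proposition \ref{window} applies with $\theta=\vartheta(\beta)$ for every $\beta\ge b_1$.

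By Section \ref{seclocal}, if $h_0$ is small, the triple $(N(t),\beta(t),\vartheta(\beta(t)))$ is admissible as long as the solution exists. We denote by $m_t$ and $\Lambda_t$ the corresponding weight and time scale.

\begin{prop}\label{global}
If \eqref{data} holds with $h_0$ small enough, the solution is global. For all $t\ge0$,
\begin{equation}\label{main}
|F(t)-M_t|\le2m_t,
\end{equation}
\begin{equation}\label{frozen}
|F(s)-M_t|\le4m_t\qquad\text{for }(t-3\Lambda_t)_+\le s\le t .
\end{equation}
\end{prop}

\begin{proof}
Consider first the triple at time $0$. Since $a\ge2\theta$, \eqref{init} allows us to compare it with $(N_0,1/h_0,\theta)$ by Lemma \ref{compare}. With \eqref{data}, this gives
\begin{equation}\label{q0}
|F_0-M|\le\Big((1+\eps^{1/2})\min\big(1,\e^{\theta(H-S)/h_0}\big)+\eps^{1/2}\Big)m .
\end{equation}
In particular, \eqref{main} holds at $t=0$.

\emph{Improvement of the bound.} Assume that the solution exists on $[0,t]$ and that $|F(s)-M_s|\le3m_s$ there. We prove \eqref{main} and \eqref{frozen} at time $t$, writing $\beta,\theta,\eps,\Lambda,M,m$ for the quantities at this time. By \eqref{ode} and \eqref{mflux},
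\begin{equation}\label{slow}
|\dot N(s)|/N(s)+\dot\beta(s)\le\beta(s)^C\e^{-\beta(s)S}.
\end{equation}
Let $t_0=(t-3\Lambda)_+$. We integrate \eqref{slow} backward from $t$, as long as $\beta(s)\ge\beta-1$. This shows that the triple varies by at most $\beta^C\e^{-2\beta\delta}\le\eps^2$ on $[t_0,t]$. Lemma \ref{compare} then gives \eqref{frozen}. If $t\ge3\Lambda$, we are in case (A) of Proposition \ref{window}. Otherwise, the proof of \eqref{q0} also applies to the triple at time $t$, and we are in case (B). This proves \eqref{main} on $\{|H-S|\ge\e^{-\beta^2}\}$.

On the remaining shell, a crude bound is enough. For $s\le t$, we have $\beta(s)\le\beta$, so $Q^+(F,F)(s)\le\beta^C$ by \eqref{iso}. Also $F_0\le\beta^C$. Moreover $F(s)\ge M_s/2$ on $\{H\le S-2\delta\}$, whence
$$\nu[F(s)]\ge\beta(s)^{-C}\e^{-\beta(s)(S-3\delta)}\ge\e^{-\beta S}\qquad\text{where }V\le S-3\delta .$$
By (T2) and Duhamel's formula for \eqref{bolt},
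$$F(t,z)\le\beta^C\Big(1+\ell(H)\sum_{k\ge0}\exp\big(-ck\,\e^{-\beta S}\big)\Big)\le\e^{2\beta S}\ell(H).$$
If $0<|H-S|<\e^{-\beta^2}$, both this quantity and $M$ are smaller than $m_2$. Thus \eqref{main} holds everywhere.

\emph{Continuation.} Let $t^*$ be the supremum of the times $t$ such that the solution exists and satisfies \eqref{main} on $[0,t]$, and suppose that $t^*<\infty$. By \eqref{slow}, $\beta(t)$ stays bounded up to $t^*$. In the rest of the proof, constants may depend on the solution. We have $F\le C\hat w$, hence $Q^+(F,F)\le Cw$ by \eqref{ww}, and therefore $F\le Cw$. By Lemma \ref{local}, the solution extends to a compact interval going beyond $t^*$. On this interval $N$ and $\beta$ are Lipschitz and $m_t\ge cw$.

Suppose that \eqref{main} holds at time $t$, and let $t'\ge t$. Integration along characteristics gives
$$F(t')\le M_t+2m_t+C(t'-t)w,\qquad F(t')\ge M_t-2m_t-C(t'-t)w .$$
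For the second inequality, note that it is trivial on $\{H\ge S\}$, while on $\{H<S\}$ trajectories do not meet the boundary and $\nu[F]$ is bounded. With Lemma \ref{compare}, we get $|F(t')-M_{t'}|\le3m_{t'}$ for $t'-t\le c$, with $c$ independent of $t$. By the previous step, \eqref{main} then holds beyond $t^*$, which is a contradiction.
\end{proof}

\section{Proof of the main results}\label{secmain}

Theorem \ref{thmglobal} follows from Section \ref{seclocal} and Proposition \ref{global}, by means of \eqref{mfacts}, $\|m\|_{L^1}\le C\eps$ and $\vartheta(\beta)\ge1/\ln\beta$.

\subsection{The Arrhenius law}\label{secarr}
On $\mathcal E$ we have $H\ge S$, so $S_*\ge S$. Let $\s\in\mathbf j$ and $z=(\s,\eta\,n(\s))$ with $\eta>0$. For both types of exit points, Taylor's formula shows that $V(x_s)<S$ for small $s>0$. These points $z_s$ belong to $\mathcal E$ and satisfy $H+V<2S+\eta^2/2$. Hence $S_*\le2S$. Since $H+V\ge2S$ where $V\ge S$, this also shows that
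\begin{equation}\label{inf}
S_*=\inf\{H+V\,;\,(x,v)\in\mathcal E,\ V(x)<S\}.
\end{equation}

\begin{prop}\label{step}
Let $t\ge0$ and $\beta=\beta(t)$. Let $T\in(0,\infty]$ be the time that $\beta(\cdot)$ then takes to reach $\beta+1$. One has $T=\e^{\beta(S_*+o(1))}$ as $\beta\to\infty$, uniformly in $t$ and in the data.
\end{prop}

\begin{proof}
\emph{Lower bound.} We may assume that $T<\infty$. By \eqref{ode}, $\int_t^{t+T}J_H\ge\beta^{-C}$. The function $\1_{\mathcal E}H$ is constant along arcs contained in $\Omega$, so Green's formula gives
$$\int_t^{t+T}J_H\le\int_{\mathcal E}HF(t)+\int_t^{t+T}\!\!\int_{\mathcal E}HQ^+(F,F).$$
The first term is at most $\beta^C\e^{-\beta S}$ by \eqref{main}. At each time, \eqref{main} also gives $F\le3\hat M+2m_2$, where $\hat M=\e^{\theta\beta H}M$ is built on the current triple. As $\hat M$ is a Maxwellian and $\theta=o(1)$,
$$Q^+(\hat M,\hat M)=\hat M\nu[\hat M]\le\beta^C\la v\ra\,\e^{-(1-o(1))\beta(H+V)}.$$
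The terms containing $m_2$ contribute $O(\e^{-K\beta})$ to $\int HQ^+(F,F)$, and $K>S_*$. By \eqref{Sstar}, we obtain $\beta^{-C}\le\beta^C\e^{-\beta S}+T\e^{-\beta(S_*-o(1))}$, which is the lower bound.

\emph{Upper bound.} The idea is that slower cooling would leave so little dissipation that the escaping states would be in equilibrium, and they would then carry away more than the total mass. Fix $\zeta>0$ and set $T_1=\e^{\beta(S_*+3\zeta)}$. Suppose that $T\ge T_1$ along a sequence of solutions and times with $\beta\to\infty$. We apply \eqref{Hthm} with $M=M_t$ and $L=\ln T_1$. In view of \eqref{HG},
\begin{equation}\label{Dtot}
\int_t^{t+T_1}\!\!\int_\Omega D\le C\beta .
\end{equation}

The trajectories which meet $\{x=0\}$ fill a null set. By \eqref{inf}, we can therefore find closed balls $B_1\subset\Omega$ and $B_2\subset\{|v|\le\bar r\}$, depending only on $\zeta$, such that:
\begin{itemize}
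\item $B_1\times B_2\subset\mathcal E$, and on $B_1$ one has $V<S$ and $2V+\bar r^2/2\le S_*+\zeta$;
\item the forward trajectories issued from $B_1\times B_2$ leave $\Omega$ before some time $T_0$, and stay at a positive distance from $x=0$ until then.
\end{itemize}
Let $u(s)=F(s)/M_s$. Below, convergence in measure refers to the normalized Lebesgue measure for $s\in[t,t+T_1]$, and to the usual measures for $x\in B_1$ and for the other variables. For $x\in B_1$, $|v|\le\bar r$ and $|v_*|^2\le2\zeta$, we have $M_s(x,v)M_s(x,v_*)\ge\beta^{-C}\e^{-\beta(S_*+2\zeta)}$. On this set, \eqref{Dtot} thus implies
\begin{equation}\label{meas}
\sqrt{u'u'_*}-\sqrt{uu_*}\to0\qquad\text{in measure.}
\end{equation}

Since $V<S$ on $B_1$, Theorem \ref{thmglobal} provides $r_0\in(0,\sqrt\zeta)$ such that $u\to1$ uniformly for $|v|\le r_0$. Assume that $u\to1$ in measure on $\{|v|\le r\}$ for some $r\ge r_0$. On the set
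$$|v|\le\min(\bar r,5r/4),\qquad |v_*|\le r_0/100,\qquad |\sigma\cdot v|\le|v|/10,$$
we have $|v'|,|v'_*|\le r$. The pre-post collisional change of variables preserves $\D v\D v_*\D\sigma$, so $u'$, $u'_*$ and $u_*$ tend to $1$ in measure on this set. By \eqref{meas}, so does $u$. The sections of this set at fixed $v\neq0$ all have the same positive measure, so $u\to1$ in measure on $\{|v|\le\min(\bar r,5r/4)\}$. After finitely many steps, we get $u\to1$ in measure on $B_1\times B_2$, where $H\le S_*+\zeta$. Hence
\begin{equation}\label{many}
\int_t^{t+T_1}\!\!\int_{B_1\times B_2}F\ge\beta^{-C}\,T_1\,\e^{-\beta(S_*+\zeta)}\longrightarrow\infty .
\end{equation}

On the other hand, \eqref{main} shows that $\nu[F]\to0$ uniformly on $\{|x|\ge c,\ |v|\le C\}$, at all times after $t$. Along the trajectories issued from $B_1\times B_2$, the function $F$ thus keeps at least half of its value until the exit. By Liouville's theorem,
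$$\int_{B_1\times B_2}F(s)\le2\big(N(s)-N(s+T_0)\big).$$
The integral in $s$ of the right hand side is at most $2T_0N(0)$, which contradicts \eqref{many}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmarr}]
If $h_*$ is small, Proposition \ref{step} shows that for every $k\ge0$, the function $\beta(\cdot)$ reaches $\beta(0)+k$ at a first time $t_k<\infty$. It also gives $t_{k+1}-t_k=\e^{(\beta(0)+k)(S_*+o(1))}$. In particular $h(t)\to0$. Let $t_k\le t<t_{k+1}$. Summing these relations and using \eqref{init}, we get $t+\e^{S_*/h_0}\le\e^{\beta(t)(S_*+o(1))}$. The reverse inequality follows from $t\ge t_k-t_{k-1}$ if $k\ge1$, and from \eqref{init} if $k=0$. The convergence of $F(t)$ is then a consequence of Theorem \ref{thmglobal}.
\end{proof}

\subsection{The Eyring--Kramers formula}

\begin{proof}[Proof of Theorem \ref{thmek}]
Fix $t>0$ and use the triple at time $t$. Laplace's method gives
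$$\int_{\Omega\times\R^3}\e^{-\beta H}=\frac{(2\pi h)^3(1+O(h))}{(\det\mathcal V_0)^{1/2}},\qquad \int_{\Gamma_+}\e^{-\beta H}\D\varsigma=2\pi h^2\sum_{\s\in\mathbf j}\frac{2\pi h\,(1+O(h))}{(\det\mathcal V_\s^\partial)^{1/2}}\,\e^{-\beta S}.$$
Hence $J_M:=\int_{\Gamma_+}M\,\D\varsigma=N\varrho\,\e^{-\beta S}(1+O(h))$. The same computation at the inverse temperature $(1-\theta)\beta$, and the fact that the density of states of $H$ is $O(\sqrt H)$, give
\begin{equation}\label{fluxes}
\int_{\Gamma_+}\big(1+\beta(H-S)\big)m\,\D\varsigma\le CJ_M,\qquad \int_{\{H\ge S\}}m\,\D x\D v\le C\beta^2J_M .
\end{equation}

Let $s_1=\min(t,\Lambda)$, and let $z\in\Gamma_+$ satisfy $t_-(z)\le s_1$ and $H<K/2$. Thanks to \eqref{frozen}, Lemma \ref{action} applies along the backward trajectory. Since $H\ge S$, we have $|\xi|^2\ge2\beta\delta$ wherever $V\le S-\delta$, so $A\le C/(\theta\beta)$ there. At the entry point $f=-M$. Duhamel's formula for \eqref{eqf} therefore yields
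$$\big|F(t,z)-(1-\e^{-\tau(z)})M(z)\big|\le\Big(\frac C{\theta\beta}+C\e^{-\theta\beta\delta}+\beta^C\e^{-\beta\delta}\Big)m\le Ch|\ln h|\,m .$$
On the rest of $\Gamma_+$, the left hand side is at most $3m$. By \eqref{fluxes}, the flux of $m$ through $\{H\ge K/2\}$ is $O(hJ_M)$. Moreover, the map $(s,z)\mapsto z_s$ sends $\D s\,\D\varsigma$ to the Lebesgue measure on $\mathcal E$, so
$$\int_{\{t_->s_1\}}m\,\D\varsigma\le\frac1{s_1}\int_{\Gamma_+}t_-\,m\,\D\varsigma=\frac1{s_1}\int_{\mathcal E}m\,\D x\D v\le\frac{C\beta^2}{s_1}J_M .$$
Altogether, $J=\big(\kappa+O(h|\ln h|+h^{-2}t^{-1})\big)J_M$. By \eqref{fluxes}, we also have $J\le CJ_M$ and $J_H=SJ+O(hJ_M)$. We conclude with \eqref{ode}, whose second equation reads $3N(1+O(h))\dot h=-(J_H-UJ)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coreyring}]
Consider the points $z\in\Gamma_+$ such that, for some $\s\in\mathbf j$,
\begin{equation}\label{typ}
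|x-\s|+|v|\le R\sqrt h,\qquad v\cdot n(\s)\ge\sqrt h/R .
\end{equation}
The proportion of $M\,\D\varsigma$ that they carry tends to $1$ as $h\to0$ and then $R\to\infty$. Fix $R$. We claim that, for small $h$, the reversed trajectory $(x_s,-v_s)$ comes within $O_R(\sqrt h)$ of a fixed point of the descending trajectory of $\s$, located in $\Omega$ close to $\s$, without leaving $\Omega$. Let $\mathsf d$ be the signed distance to $\partial\Omega$, positive in $\Omega$.

If $\partial_nV(\s)>0$, then $\mathsf d(x_s)$ has a positive derivative at $s=0$. Its second derivative is close to $\partial_nV(\s)$ on a fixed short interval. The claim then follows from the smoothness of the flow.

If $\s$ is a saddle point with negative eigenvalue $-\omega^2$, set $y=(\s-x)\cdot n(\s)$ and $u=\dot y+\omega y$. The linearized flow at $(\s,0)$ has one hyperbolic block and two elliptic ones. We can thus complete $u$ into local coordinates $(u,\mathsf w)\in\R\times\R^5$ in which the unstable curve is $\{\mathsf w=0\}$ and
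$$\dot u=\omega u+O(u^2+|\mathsf w|^2),\qquad \dot{\mathsf w}=\mathsf B\mathsf w+O\big((|u|+|\mathsf w|)|\mathsf w|\big),\qquad \mathsf B\mathsf w\cdot\mathsf w\le0 .$$
By \eqref{typ}, we initially have $u\ge\sqrt h/(2R)$ and $|\mathsf w|\le C_R\sqrt h$. Let $r$ be a small constant. As long as $u\le r$ and $|\mathsf w|\le2C_R\sqrt h$, we have $\dot u\ge\omega u/2$. This phase thus lasts a time $O_R(|\ln h|)$, and $\int u\,\D s\le2r/\omega$ over it. By Gronwall's lemma, $|\mathsf w|<2C_R\sqrt h$ throughout, so the phase ends with $u=r$. Meanwhile $\dot{\mathsf d}+\omega\mathsf d=u+O(u^2+|\mathsf w|^2)>0$, so the trajectory stays in $\Omega$. This proves the claim.

From there on, the trajectory follows the descending one for a bounded time, and passes within $O_R(\sqrt h)$ of the origin with a speed close to $\sqrt{2S}$. It spends a time at least $\sqrt h$ in a region where $\nu\ge c_RNh^{-3/2}$. Hence $\tau(z)\ge c_RN/h$, and $\kappa\to1$.

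For a given solution, Theorem \ref{thmarr} shows that $h\to0$, $N/h\to\infty$ and $h^2t\to\infty$ as $t\to\infty$. By Theorem \ref{thmek},
$$\frac\D{\D t}\big(h^2\e^{S/h}\big)=(2h-S)\,\e^{S/h}\,\dot h\longrightarrow\frac{S^2\varrho}3 .$$
Therefore $(S/h)^{-2}\e^{S/h}\sim\varrho t/3$, from which the two asymptotic formulas follow. Comparing with Theorem \ref{thmarr} gives $S_*=S$.
\end{proof}

\appendix

\section{A Korn type inequality}\label{appkorn}

The norm of a polynomial in $v$ is understood as the norm of its coefficients.

\begin{lem}\label{korn}
Let $B\subset\Omega$ be a ball centered at $0$ and $\mathcal O=(0,1)\times B$. Let $p=\alpha+b\cdot v+\gamma|v|^2$ have coefficients in $L^2(\mathcal O)$. In case b) of Hypothesis \ref{hrig}, assume that $p$ is even in $(x,v)$. Then
$$\min_{\alpha_0,\alpha_1\in\R}\|p-\alpha_0-\alpha_1H\|_{L^2(\mathcal O)}\le C_B\|(\partial_t+X)p\|_{H^{-1}(\mathcal O)}.$$
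\end{lem}

\begin{proof}
The coefficients of $(\partial_t+v\cdot\partial_x)p$ are
$$A_0=\partial_t\alpha,\qquad A_1=\partial_tb+\partial_x\alpha,\qquad A_2=\partial_t\gamma\,\mathrm{Id}+\partial_x^{\rm sym}b,\qquad A_3=\partial_x\gamma .$$
The second derivatives of $b$ in $x$ are linear combinations of first derivatives of $\partial_x^{\rm sym}b$, hence of $\partial_xA_2$ and $\partial_tA_3$. Moreover
$$\partial_t^2b=\partial_tA_1-\partial_xA_0,\qquad \partial_x^3\alpha=\partial_x^2A_1-\partial_t\partial_x^2b,\qquad \partial_t^3\gamma\,\mathrm{Id}=\partial_t^2A_2-\partial_x^{\rm sym}\partial_t^2b .$$
Thus every derivative of order three of $(\alpha,b,\gamma)$ is a combination of derivatives of order two of the $A_j$. On a bounded Lipschitz domain, Ne\v cas' inequality \cite{Ne,AG} states that $\|g\|_{H^k}\le C(\|g\|_{H^{k-1}}+\|\nabla g\|_{H^{k-1}})$ for every $k\in\mathbb Z$. Using it for $k=0,-1,-2$, we get
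$$\|p\|_{L^2}\le C\big(\|\nabla_{t,x}^3p\|_{H^{-3}}+\|p\|_{H^{-1}}\big)\le C\big(\|(\partial_t+X)p\|_{H^{-1}}+\|p\|_{H^{-1}}\big).$$
The embedding $L^2\subset H^{-1}$ is compact, so $\partial_t+X$ has closed range. It remains to show that its kernel is spanned by $1$ and $H$.

This computation goes back to Boltzmann; see \cite{CDHMMS}. Changing notation, write an element of the kernel as $\alpha+b\cdot v+\gamma H$. Then
$$\partial_x\gamma=0,\qquad \partial_x^{\rm sym}b=-\tfrac12\gamma'\,\mathrm{Id},\qquad \partial_tb+\partial_x\alpha=0,\qquad \partial_t\alpha+\gamma'V=b\cdot\partial_xV .$$
The first three equations give $b=b_0(t)+\varpi\wedge x-\frac12\gamma'(t)x$ with a constant $\varpi\in\R^3$, and $\alpha=\alpha_0(t)-b_0'\cdot x+\frac14\gamma''|x|^2$. The last one becomes
$$\alpha_0'-b_0''\cdot x+\tfrac14\gamma'''|x|^2+\tfrac12\gamma'(2V+x\cdot\partial_xV)-b_0\cdot\partial_xV-\varpi\cdot(x\wedge\partial_xV)=0 .$$
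Taking $x=0$ gives $\alpha_0'=0$. In case a), it follows that $b_0$, $\varpi$ and $\gamma'$ vanish. In case b), $b_0=0$ by parity. In an eigenbasis of $\mathcal V_0$, the quadratic parts of the remaining five functions are $|x|^2$, $2\sum\omega_i^2x_i^2$ and $\pm(\omega_i^2-\omega_j^2)x_ix_j$ for $i<j$. These are independent, so again $\varpi$ and $\gamma'$ vanish.
\end{proof}

For $V=\frac12\sum\omega_i^2x_i^2+\sum x_i^4$ with distinct $\omega_i$, the same observation shows that the Taylor polynomials of order three of the eleven functions of Hypothesis \ref{hrig} are independent. Condition a) therefore holds whenever the $4$-jet of $V$ at $0$ lies outside a proper algebraic set.

\section{A non-trapping criterion and examples}\label{appex}

\begin{lem}\label{crit}
There exists $\eta_0>0$, depending only on $V$ near the saddle points, with the following property. Assume Hypothesis \ref{hwell}, and suppose that the saddle points $\s\in\mathbf j$ have disjoint open neighborhoods $\mathcal U_\s$ such that
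\begin{itemize}
\item[i)] $|x-\s|^2\le\eta_0\,(\s-x)\cdot n(\s)$ on $\overline\Omega\cap\mathcal U_\s$;
\item[ii)] every complete trajectory lying over $\overline\Omega\cap\{V\ge S\}$ stays in $\mathcal U=\bigcup\mathcal U_\s$.
\end{itemize}
Then Hypothesis \ref{htrap} holds. If there is no saddle point, ii) means that no such trajectory exists.
\end{lem}

\begin{proof}
There is an integer $k>1/S$ such that every arc of duration $2k$ over $\overline\Omega\cap\{V\ge S-1/k\}$ has its midpoint in $\mathcal U$. Otherwise, since these arcs have bounded energies, a limit of them would contradict ii). Take $S_0=S-1/k$, and consider an arc over $\overline\Omega\cap\{V\ge S_0\}$ defined on $[-T-k,T+k]$, with $T\ge1$. On $[-T,T]$, it stays in one of the $\mathcal U_\s$. Let $-\omega^2$ be the negative eigenvalue at $\s$. By i), the function $y=(\s-x)\cdot n(\s)$ satisfies $y\ge0$ and
$$\ddot y=\omega^2y+O(|x-\s|^2)\ge\omega^2y/4$$
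if $\eta_0$ is small. The maximum principle gives $y\le C\e^{-\omega T/2}$ on $[-1,1]$. The same bound holds for $|x-\s|^2$ by i), and for $|v|^2$ by interpolation, since $|\ddot x|\le C|x-\s|$. Hence $|H-S|\le C\e^{-\omega T/2}$.
\end{proof}

Both of the following examples satisfy Hypothesis \ref{hwell} and case b) of Hypothesis \ref{hrig}. In both, $V\le S+O(\zeta)$ on $\Omega$. As $\zeta\to0$, complete trajectories over $\overline\Omega\cap\{V\ge S\}$ can thus only accumulate on trajectories along which $V=S$.

\begin{exam}[Escape through saddle points]\label{exsaddle}
Let $1,\omega_2,\omega_3$ be distinct positive numbers, and
$$V=\frac{x_1^2}2-\frac{x_1^4}4+\frac{\omega_2^2x_2^2+\omega_3^2x_3^2}2,\qquad \Omega=\Big\{|x_1|<1,\ V<\frac14+\zeta(1-x_1^2)\Big\}.$$
Here $S=1/4$ and the exit points are the saddle points $(\pm1,0,0)$. Along a complete trajectory with $|x_1|\le1$ and $V=S$, the function $(1-x_1^2)^2=2(\omega_2^2x_2^2+\omega_3^2x_3^2)$ is a trigonometric polynomial of time. The non constant bounded solutions of $\ddot x_1=x_1^3-x_1$ are rescaled $\mathrm{sn}$ or $\tanh$ functions, which have complex poles. So $x_1$ is constant. Then $x_2=x_3=0$ because $\omega_2\ne\omega_3$, and the trajectory is one of the two equilibria.

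On $\overline\Omega\cap B(\s,r)$, we have $|x-\s|^2\le C(r+\zeta)(1-|x_1|)$. Lemma \ref{crit} thus applies with $\mathcal U_\s=B(\s,r)$, if $r$ and then $\zeta$ are small. The exit points are joined to the minimum along the first axis, so Corollary \ref{coreyring} holds, with $\varrho=1/\pi$.
\end{exam}

\begin{exam}[An activation energy larger than the depth]\label{exharm}
For $\mathbf e\in\R^3\setminus\{0\}$, let
$$V=\frac{x_1^2+4x_2^2+9x_3^2}2,\qquad \Omega=\big\{V<1+\zeta\,\mathrm{dist}(x,\R\mathbf e)^2\big\}.$$
Here $S=1$ and the two exit points lie on $\R\mathbf e$. Since the frequencies are distinct, $V$ is not constant along any non zero trajectory, and Lemma \ref{crit} applies for small $\zeta$. If $\mathbf e=(1,0,0)$, Corollary \ref{coreyring} holds.

If $\mathbf e=(1,1,1)$, then $S_*>S$. Indeed, all trajectories are $2\pi$-periodic, so exit times are bounded on $\mathcal E$. If $S_*$ were equal to $S$, a minimizing sequence in \eqref{Sstar} would have $x\to0$ and $H\to S$. Its limit would give a trajectory $x_j=A_j\sin(jt)$ which comes to rest at an exit point. This requires $A_1A_2\neq0$ and $\cos t=\cos2t=0$, which is impossible.
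\end{exam}

\end{document}
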